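# On the section conjecture for a single curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Grothendieck's section conjecture for any one hyperbolic curve, over the finite extensions of its field of definition, implies the birational section conjecture for all curves over all number fields. It also implies the section conjecture for every hyperbolic curve of genus 0 or 1. If the given curve is projective, we obtain in addition every curve of genus 2, the hyperelliptic curves, the Fermat curves and the modular curves $X(N)$. The transfer is quantitative: extensions of bounded degree suffice for all projective curves of genus 2 over a given field, and one extension suffices for each of them. The method does not reach the general curve of genus at least 3.

**Keywords:** Section conjecture, Belyi map, Chevalley–Weil theorem, finite descent obstruction.

## 1. Introduction.

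Let $U$ be a smooth, geometrically connected curve over a number field $K$, obtained by removing $r$ geometric points from a projective curve $C$ of genus $g$. Suppose that $U$ is *hyperbolic*, that is, $2-2g-r<0$. The decomposition groups of the rational points of $C$ provide sections of the projection $\pi_1(U)\to G_K$, called *geometric*. A. Grothendieck [6] predicted that there are no others.

**Conjecture 1.1 (Sections).** *Every section of $\pi_1(U)\to G_K$ is geometric.*

**Conjecture 1.2 (Birational sections).** *For every smooth projective curve $C/K$, every section of $G_{K(C)}\to G_K$ is geometric.*

The $p$-adic analogue of Conjecture 1.2 is a theorem of J. Koenigsmann [8]. That of Conjecture 1.1, for projective curves, is proved in a recent preprint of OpenAI [11]. We call a section *Selmer* if it is geometric over every completion of $K$. By [11], every section is Selmer (Lemma 6.2). We nevertheless state our results for Selmer sections, so that their proofs do not depend on that preprint.

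Several authors have reduced these conjectures to particular curves. H. Esnault and P. H. Hai [5] used Belyi's theorem to reduce Conjecture 1.1 to $\mathbf P^1\setminus\{0,1,\infty\}$, assuming that sections lift to open subsets. G. Bresciani [3] has since shown that, over finitely generated fields, this lifting conjecture is equivalent to the section conjecture. Without any such assumption, M. Stoll [16, §9] observed that his finite descent conjecture for $y^2=x^6+1$, over all number fields, implies it for all hyperelliptic curves. He relies on the correspondences of F. Bogomolov and Yu. Tschinkel [2], extended by B. Poonen [12]. In the birational setting, M. Saïdi [13] passes from the curves of a given genus to the projective line.

In these works the test curves are prescribed. We ask whether the test curve can be *arbitrary*. Fix a hyperbolic curve $X$ over a number field $k$, and an integer $n\ge1$.

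**Hypothesis 1.3 $(\mathbf S_{X,n})$.** *For every number field $L$ with $[L:\mathbf Q]\le n$ and every embedding $k\to L$, all Selmer sections of $X_L$ are geometric.*

This is implied by Conjecture 1.1 for the curves $X_L$.

**Theorem 1.4.** *There is an integer $\delta$, depending only on $X$, such that $(\mathbf S_{X,\delta n})$ has the following consequences for every number field $K$ of degree at most $n$.*

*i) Every Selmer section of $\mathbf P^1_K\setminus\{0,1,\infty\}$ is geometric.*

*ii) Conjecture 1.2 holds for every curve over $K$.*

*iii) If $X$ is projective, every Selmer section of every projective curve of genus 2 over $K$ is geometric.*

We say that a projective curve *has a Galois pencil* if, over $\overline{\mathbf Q}$, it is a Galois cover of $\mathbf P^1$. Hyperelliptic curves, superelliptic curves, Fermat curves and the curves $X(N)$ are examples.

**Theorem 1.5.** *Assume $(\mathbf S_{X,n})$ for all $n$. Let $U$ be a hyperbolic curve over a number field. Every Selmer section of $U$ is geometric in each of the following cases:*

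*a) $U$ has genus 0 or 1;*

*b) $X$ is projective, and the completion of $U$ has genus at least 2 and a Galois pencil.*

For a given projective curve, one field is enough.

**Theorem 1.6.** *Suppose that $X$ is projective. Let $C/K$ be a projective curve of genus at least 2 with a Galois pencil. There is a number field $L$ with the following property: if the Selmer sections of $X_L$ are geometric for each embedding $k\to L$, then so are those of $C$.*

These statements rest on an unconditional one, which is a form for sections, including those of affine curves, of a theorem of Stoll.

**Theorem 1.7.** *Let $\varphi:V\to X$ be a nonconstant $K$-morphism of hyperbolic curves over a number field $K$. A Selmer section $t$ of $V$ is geometric if and only if $\varphi_*t$ is geometric.*

The device of lifting along a Belyi map, with the field controlled by the Chevalley–Weil theorem, in order to exploit a hypothesis on a single curve, was used for height bounds by L. Moret-Bailly [10] and A. Surroca [17]. Theorems 1.4 i)–ii), 1.5 a) and 1.7 use only published results. Theorems 1.4 iii), 1.5 b) and 1.6 also use the recent preprint of F. Buonerba [4] on universal curves.

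We fall short of reducing the whole of Conjecture 1.1 to one curve: the general curve of genus at least 3 is not covered (Remark 6.6). Nor do we prove Hypothesis 1.3 for all $n$ for any curve.

Section 2 collects notation and lemmas, among them a Chevalley–Weil theorem for sections. Theorem 1.7 is proved in Section 3, and birational sections are treated in Section 4. In Section 5 we follow Hypothesis 1.3 along morphisms of curves. Section 6 contains the proofs of Theorems 1.4, 1.5 and 1.6, and their consequences.

## 2. Notation and preliminaries.

A *curve* $U$ is smooth and geometrically connected over its field of constants $K_U$. This is a number field unless stated otherwise. A *morphism of curves* $V\to U$ is a dominant morphism of schemes. It induces an embedding $K_U\to K_V$. The degree of a finite étale morphism is its degree as a morphism of schemes, so it includes the factor $[K_V:K_U]$.

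Let $U$ be hyperbolic over a field $F$ of characteristic zero, with completion $C$. We have the exact sequence
$$1\longrightarrow\Delta\longrightarrow\pi_1(U)\longrightarrow G_F\longrightarrow 1 .$$
Let $\widetilde C$ be the set of closed points of the normalization of $C$ in a universal pro-étale cover of $U$. The group $\pi_1(U)$ acts on $\widetilde C$, and the stabilizers are the decomposition groups. Thus a continuous section $s$ is geometric precisely when $s(G_F)$ fixes a point of $\widetilde C$.

A *neighbourhood* of $s$ is an open subgroup $H\supset s(G_F)$. It corresponds to a geometrically connected étale cover $U_H\to U$ over $F$, whose completion we denote by $C_H$. Then $s$ is also a section of $U_H$, and
$$C_H(\overline F)=(H\cap\Delta)\backslash\widetilde C,\tag{1}$$
with $G_F$ acting through $s$.

Every neighbourhood contains one of the form $\Delta' s(G_F)$, where $\Delta'$ is open in $\Delta$ and normal in $\pi_1(U)$. Since $U$ is hyperbolic, $C_H$ has genus at least 2 for all sufficiently small $H$.

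The first two lemmas are classical; see A. Tamagawa [18] and J. Stix [15].

**Lemma 2.1.** *Let $F$ be a number field or one of its completions. A section $s$ is geometric if and only if $C_H(F)\ne\emptyset$ for every neighbourhood $H$ of $s$.*

**Proof of Lemma 2.1.** We have $\widetilde C=\varprojlim\Delta'\backslash\widetilde C$. By (1), the set of fixed points of $s(G_F)$ is therefore $\varprojlim_H C_H(F)$.

Over a local field the sets $C_H(F)$ are compact. Over a number field they are finite for small $H$, by Faltings's theorem. In both cases the limit is nonempty if and only if every term is. $\square$

**Lemma 2.2.** *Let $F$ be a number field or a $p$-adic field, and $C/F$ a projective curve of genus at least 2. Two points of $\widetilde C$ fixed by the same section of $C$ have the same image in $C(F)$.*

**Proof of Lemma 2.2.** Let $y,y'$ be the images and $J$ the Jacobian of $C$. The Kummer class of $y-y'$ in $H^1(F,J[m])$ is the difference of the abelianized sections of $y$ and $y'$. It therefore vanishes, so $y-y'\in mJ(F)$ for every $m$.

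The group $J(F)$ is finitely generated or profinite. Hence $y-y'=0$ in $J$, and $y=y'$. $\square$

Now let $F=K$ be a number field. Let $K'$ be a finite extension or a completion of $K$. A section $s$ restricts to a section $s_{K'}$ of $U_{K'}$. The curve attached to the neighbourhood $\Delta's(G_{K'})$ is the base change of the one attached to $\Delta's(G_K)$, and these neighbourhoods are cofinal. Lemma 2.1 thus gives
$$s\text{ is Selmer}\iff C_H(K_v)\neq\emptyset\text{ for every neighbourhood $H$ and every place }v.\tag{2}$$

**Lemma 2.3.** *Each of the properties "geometric" and "Selmer" is preserved by:*

*i) restriction to a finite extension of $K$;*

*ii) direct image under a nonconstant $K$-morphism of hyperbolic curves;*

*iii) passing from $U$ to $U_H$, for a neighbourhood $H$.*

**Proof of Lemma 2.3.** We use Lemma 2.1 and (2). Assertion i) follows from the description of the neighbourhoods of $s_{K'}$.

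For ii), let $\varphi:V\to U$ be the morphism and $t$ a section of $V$. If $H$ is a neighbourhood of $\varphi_*t$, then $H'=\varphi_*^{-1}(H)$ is a neighbourhood of $t$. The induced morphism $V_{H'}\to U_H$ extends to the completions, and carries global or local points to such points.

For iii), a neighbourhood in $\pi_1(U_H)$ is also one in $\pi_1(U)$. $\square$

The converse of i) also holds for geometric sections (compare [15]).

**Lemma 2.4.** *Let $M/K$ be a finite extension. If $s_M$ is geometric, then $s$ is geometric.*

**Proof of Lemma 2.4.** We may assume that $M/K$ is Galois. Let $\tilde x\in\widetilde C$ be fixed by $s(G_M)$. Let $H$ be a neighbourhood of $s$ for which $C_H$ has genus at least 2, and let $y\in C_H(M)$ be the image of $\tilde x$.

Take $\tau\in G_K$. Since $G_M$ is normal in $G_K$, the point $s(\tau)\tilde x$ is also fixed by $s(G_M)$. By (1), it lies over $\tau y$. Map both points to the universal cover of $C_H$ and apply Lemma 2.2 over $M$. This gives $\tau y=y$.

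Thus $y\in C_H(K)$, and Lemma 2.1 applies. $\square$

The next lemma is the Chevalley–Weil theorem with a section in place of a point.

**Lemma 2.5.** *Let $V\to U$ be a finite étale morphism of hyperbolic curves, of degree $d$. Let $s$ be a Selmer section of $U$ over $K=K_U$. There are an extension $M/K$ of degree at most $d$ and a $K$-embedding $K_V\to M$ such that $s_M$ is the image of a Selmer section of $V_M$.*

*If $U$ is projective, then $M/K$ is unramified outside a finite set of places $S$ that depends only on $V\to U$.*

**Proof of Lemma 2.5.** Let $\Gamma\subset\pi_1(U)$ be an open subgroup of index $d$ corresponding to $V$. Define $M$ by $G_M=s^{-1}(\Gamma)$, so that $[M:K]\le d$. The image of $\Gamma$ in $G_K$ is $G_{K_V}$, and it contains $G_M$. Hence $K_V\subset M$.

The group $\pi_1(V_M)$ is the inverse image of $G_M$ in $\Gamma$. It contains $s(G_M)$, so it is a neighbourhood of $s_M$. The first assertion follows from Lemma 2.3 i) and iii).

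Suppose that $U$ is projective. Choose a finite set $S$, containing the archimedean places, such that $V\to U$ extends to a finite étale morphism of proper $O_{K,S}$-schemes. For $v\notin S$, the section $s_{K_v}$ comes from a point of $U(K_v)$, which extends to an $O_v$-point.

The set $\pi_1(U)/\Gamma$, with $G_{K_v}$ acting through $s$, is the geometric fibre of $V$ over this point. It is therefore unramified at $v$. Since $G_M$ is the stabilizer in $G_K$ of one of its elements, $M/K$ is unramified at $v$. $\square$

## 3. From a curve to the curves above it.

Let $Y/K$ be a projective curve of genus at least 2. Following [16], we write $Y(\mathbf A_K)_\bullet$ for the adelic points of $Y$, each archimedean factor being replaced by its set of connected components.

An adelic point *survives finite descent* if, for every $Y$-torsor under a finite étale $K$-group scheme, it lifts to an adelic point of some twist of that torsor. Such points form the subset $Y(\mathbf A_K)_\bullet^{\text{f-cov}}$.

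We use the following consequence of [16, Theorem 8.2].

**Theorem 3.1 (Stoll).** *Let $D\subset Y$ be a finite subscheme and $(y_v)\in Y(\mathbf A_K)_\bullet^{\text{f-cov}}$. If $y_v\in D(K_v)$ for every finite place $v$, then $(y_v)$ comes from a point of $D(K)$.*

Let $t$ be a Selmer section of $Y$. For each place $v$, choose a point $y_v\in Y(K_v)$ that induces $t_{K_v}$. We call these the *local points* of $t$. At the finite places they are unique, by Lemma 2.2.

The point $(y_v)$ survives finite descent. Indeed, a torsor under a finite étale group scheme $G$ has a class in $H^1(\pi_1(Y),G(\overline K))$. Its pullback by $t$ is a class $\xi\in H^1(K,G)$, whose localization at $v$ is the class of the fibre over $y_v$. Thus $(y_v)$ lifts to the twist by $\xi$.

**Proposition 3.2.** *Let $t$ be a Selmer section of $Y$. If its local points at all finite places lie in one finite subscheme $D\subset Y$, then $t$ is geometric.*

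**Proof of Proposition 3.2.** Let $H$ be a neighbourhood of $t$. By Lemma 2.3, $t$ is a Selmer section of $Y_H$. By Lemma 2.2, its local points on $Y_H$ at the finite places map to its local points on $Y$. They therefore lie in the inverse image of $D$, which is finite.

Theorem 3.1, applied to $Y_H$, gives $Y_H(K)\neq\emptyset$. We conclude by Lemma 2.1. $\square$

**Proof of Theorem 1.7.** One direction is Lemma 2.3 ii). Suppose that $\varphi_*t$ is geometric.

Choose a neighbourhood $H_0$ of $\varphi_*t$ such that the completion $Z$ of $X_{H_0}$ has genus at least 2. By Lemma 2.3, the image of $\varphi_*t$ in $\pi_1(Z)$ is geometric. Let $z\in Z(K)$ be the corresponding point.

Let $H$ be any neighbourhood of $t$ contained in $\varphi_*^{-1}(H_0)$, and let $Y$ be the completion of $V_H$. We have a commutative diagram of nonconstant $K$-morphisms
$$\begin{array}{ccc}V_H&\longrightarrow&X_{H_0}\\ \downarrow&&\downarrow\\ Y&\overset{f}{\longrightarrow}&Z.\end{array}$$
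In particular $Y$ has genus at least 2. The image $\bar t$ of $t$ in $\pi_1(Y)$ is Selmer, by Lemma 2.3. Let $(y_v)$ be its local points.

At a finite place $v$, the section $(f_*\bar t)_{K_v}$ is induced both by $f(y_v)$ and by $z$. Lemma 2.2 gives $f(y_v)=z$. By Proposition 3.2 with $D=f^{-1}(z)$, the section $\bar t$ is geometric, so $Y(K)\ne\emptyset$.

The neighbourhoods $H$ considered are cofinal. Hence $t$ is geometric, by Lemma 2.1. $\square$

## 4. $\mathbf P^1\setminus\{0,1,\infty\}$ and birational sections.

Put $T=\mathbf P^1_{\mathbf Q}\setminus\{0,1,\infty\}$. To pass from $T$ to the birational conjecture, no extension of the ground field is needed.

We use one consequence of Koenigsmann's local theorem [8, §2.3]: *if $C$ is a smooth projective curve over a number field $K$ and $G_{K(C)}\to G_K$ has a section, then $C$ has a point over every completion of $K$.*

**Proposition 4.1.** *If every Selmer section of $T_K$ is geometric, then Conjecture 1.2 holds for every curve over $K$.*

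**Proof of Proposition 4.1.** Let $\sigma$ be a section of $G_{K(C)}\to G_K$. Each open subgroup $H\supset\sigma(G_K)$ is the absolute Galois group of the function field of a projective curve $C_H/K$. By Koenigsmann's theorem, all the curves $C_H$ have points over every completion.

Fix $H$. Choose a nonconstant function $\varphi\in K(C_H)$ and put $V=\varphi^{-1}(T_K)$. This curve has at least three geometric punctures, so it is hyperbolic.

Let $t$ be the image of $\sigma$ under the surjection $H\to\pi_1(V)$. The completed curves attached to the neighbourhoods of $t$ are among the curves $C_{H'}$. By (2), $t$ is Selmer. Hence $\varphi_*t$ is Selmer, and so geometric by assumption. By Theorem 1.7, $t$ is geometric. Thus $C_H(K)\ne\emptyset$.

The neighbourhoods of $t$ also show that $C_{H'}$ has genus at least 2 for small $H'$. The sets $C_{H'}(K)$ are then finite and nonempty, so their inverse limit is nonempty.

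As in Lemma 2.1, this limit is the set of fixed points of $\sigma(G_K)$ among the closed points of the normalization of $C$ in $\overline{K(C)}$. Hence $\sigma$ is geometric. $\square$

## 5. Reduction morphisms.

Hypothesis 1.3 makes sense for every hyperbolic curve. It goes up along any morphism of curves at no cost. It goes down along a finite étale morphism, at the cost of the degree.

**Proposition 5.1.** *Let $V\to X$ be a morphism of hyperbolic curves. Then $(\mathbf S_{X,n})$ implies $(\mathbf S_{V,n})$.*

**Proposition 5.2.** *Let $V\to U$ be a finite étale morphism of hyperbolic curves, of degree at most $d$. Then $(\mathbf S_{V,dn})$ implies $(\mathbf S_{U,n})$.*

**Proof of Proposition 5.1.** An embedding $K_V\to L$ gives an embedding $K_X\to L$ and a nonconstant $L$-morphism $V_L\to X_L$. If $[L:\mathbf Q]\le n$, the image of a Selmer section of $V_L$ is Selmer, hence geometric. Apply Theorem 1.7. $\square$

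**Proof of Proposition 5.2.** Let $[L:\mathbf Q]\le n$, and let $s$ be a Selmer section of $U_L$. Let $W$ be a connected component of $V\times_UU_L$. It is obtained from $V$ by extension of constants, and is finite étale over $U_L$ of degree at most $d$.

By Lemma 2.5, there is an extension $M/L$ with $[M:\mathbf Q]\le dn$ such that $s_M$ is the image of a Selmer section of $W_M=V_M$. That section is geometric by assumption. Hence $s_M$ is geometric by Lemma 2.3, and $s$ is geometric by Lemma 2.4. $\square$

**Definition 5.3.** For hyperbolic curves $U$ and $X$, we write $U\Rightarrow_dX$ if there is a diagram of morphisms of curves
$$U\longleftarrow V\longrightarrow X$$
whose left arrow is finite étale of degree at most $d$. We write $U\Rightarrow X$ if this holds for some $d$.

For projective curves this is the relation of [2], with the degree recorded. Any such diagram over $\overline{\mathbf Q}$ descends to a number field, so the relation $U\Rightarrow X$ can be checked over $\overline{\mathbf Q}$.

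The relations compose:
$$U\Rightarrow_dW\ \text{ and }\ W\Rightarrow_{d'}X\quad\text{imply}\quad U\Rightarrow_{dd'}X.\tag{3}$$
Indeed, let $V$ and $V'$ be the middle curves of the two diagrams. A connected component of $V\times_WV'$ is finite étale over $V$ of degree at most $d'$. It dominates $W$, hence also $V'$ and $X$.

Propositions 5.1 and 5.2 together give the following.

**Corollary 5.4.** *If $U\Rightarrow_dX$, then $(\mathbf S_{X,dn})$ implies $(\mathbf S_{U,n})$.*

**Proposition 5.5.** *Let $C/K$ be projective, with $C\Rightarrow X$. There is a number field $L$ such that, if the Selmer sections of $X_L$ are geometric for each embedding $K_X\to L$, then those of $C$ are geometric.*

**Proof of Proposition 5.5.** Take a diagram $C\leftarrow V\to X$ whose left arrow has degree $d$, and let $S$ be as in Lemma 2.5. Let $L$ be the compositum of all extensions of $K$ of degree at most $d$ that are unramified outside $S$. By Hermite's theorem, $L$ is a number field.

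Let $s$ be a Selmer section of $C$. By Lemmas 2.5 and 2.3, $s_L$ is the image of a Selmer section $t$ of $V_L$, for some embedding $K_V\to L$. The image of $t$ in $\pi_1(X_L)$ is Selmer, hence geometric. So $t$ is geometric by Theorem 1.7. Then $s_L$ is geometric, and so is $s$ by Lemma 2.4. $\square$

## 6. Applications.

We begin with the two theorems that supply the diagrams.

**Theorem (Belyi [1]).** *Let $C$ be a projective curve over $\overline{\mathbf Q}$ and $\Sigma\subset C(\overline{\mathbf Q})$ a finite set. There is a finite morphism $f:C\to\mathbf P^1$, étale over $T$, with $f(\Sigma)\subset\{0,1,\infty\}$.*

**Theorem (Buonerba [4]).** *Let $C/\overline{\mathbf Q}$ be a projective curve of genus at least 2 with a Galois pencil. Every projective curve over $\overline{\mathbf Q}$ is dominated by a connected finite étale cover of $C$.*

### 6.1. Proofs of the main theorems.

We need a bound that is uniform over all curves of genus 2. Let $Q/\mathbf Q$ be the Fermat quartic $u^4+v^4=w^4$. The function $(u/w)^4$ is a Galois pencil on $Q$ of degree 16. It has ramification index 4 at all points above $0,1,\infty$, and is unramified elsewhere.

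The next lemma is a variant of the construction of Bogomolov and Tschinkel [2].

**Lemma 6.1.** *Every projective curve $C$ of genus 2 satisfies $C\Rightarrow_{92160}Q$.*

**Proof of Lemma 6.1.** Let $x:C\to\mathbf P^1$ be the canonical double cover. After an extension of constants of degree at most $720$, its branch points $b_1,\dots,b_6$ are rational. Choose the coordinate so that they are all finite.

Let $E$ be the smooth projective curve of genus 1 defined by
$$y^2=\prod_{i=1}^4\frac{x-b_i}{b_5-b_i},$$
with origin $O=(b_5,1)$. The group $E[2]$ is rational, since it consists of the differences of the points $(b_i,0)$ for $i\le4$.

Let $C_1$ be a connected component of the normalization of $C\times_{\mathbf P^1}E$. By Abhyankar's lemma, $C_1\to C$ is étale, of degree at most 2. Above $b_5$, the cover $C\to\mathbf P^1$ has index 2 and the cover $E\to\mathbf P^1$ is unramified. Thus $C_1\to E$ has index 2 at every point above $O$.

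Let $C_2$ be a connected component of the pullback of $[2]:E\to E$ along $C_1\to E$. It is étale over $C_1$, of degree at most 4. Its second projection $g:C_2\to E$ has index 2 at every point above $E[2]$.

Let $\psi:E\to\mathbf P^1$ be the quotient by $-1$, normalized so that $0,1,\infty$ are three of its four branch points. Then $\psi\circ g$ has index 4 at every point above $0,1,\infty$.

Finally, let $C_3$ be a connected component of the normalization of $C_2\times_{\mathbf P^1}Q$. By Abhyankar's lemma it is étale over $C_2$, of degree at most 16. It dominates $Q$. The total degree is at most $720\cdot2\cdot4\cdot16=92160$. $\square$

**Proof of Theorem 1.4.** Apply Belyi's theorem to the completion of $X$, taking for $\Sigma$ the set of punctures. The map $f$ is defined over a finite extension $k'$ of $k$. The curve $V=f^{-1}(T_{k'})$ is open in $X_{k'}$, and finite étale over $T$ of degree $d_1=[k':\mathbf Q]\deg f$. Thus
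$$T\Rightarrow_{d_1}X.\tag{4}$$
For any $\delta\ge d_1$, assertion i) follows from Corollary 5.4. Assertion ii) then follows from Proposition 4.1.

If $X$ is projective, Buonerba's theorem gives $Q\Rightarrow_{d_2}X$, with $d_2$ depending only on $X$. By Lemma 6.1 and (3), every projective curve $C$ of genus 2 satisfies $C\Rightarrow_{92160\,d_2}X$. Corollary 5.4 gives iii), with $\delta=\max\{d_1,92160\,d_2\}$. $\square$

**Proof of Theorem 1.5.** By Corollary 5.4, it suffices to prove that $U\Rightarrow X$. We may work over $\overline{\mathbf Q}$.

If $U$ has genus 0, it is isomorphic to an open subset of $T$.

If $U$ has genus 1, write $U\subset E\setminus\{O\}$ for an elliptic curve $E$. The étale cover $[2]^{-1}(U)$ is contained in $E\setminus E[2]$. The latter maps to $T$ through the quotient by $-1$.

In both cases $U\Rightarrow T$, and a) follows from (3) and (4).

In case b), let $C$ be the completion of $U$. Then $U\Rightarrow_1C$, and $C\Rightarrow X$ by Buonerba's theorem. $\square$

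**Proof of Theorem 1.6.** Combine Buonerba's theorem with Proposition 5.5. $\square$

### 6.2. Arbitrary sections.

This paragraph uses the main theorem of [11]: *every section of a smooth, projective, geometrically connected curve of genus at least 2 over a finite extension of $\mathbf Q_p$ is geometric.* We also use the classical fact that such a curve over $\mathbf R$ has a real point whenever it has a section (see [15]).

**Lemma 6.2.** *Every section of a hyperbolic curve over a number field is Selmer.*

**Proof of Lemma 6.2.** For each sufficiently small neighbourhood $H$, the curve $C_H$ has genus at least 2 and has a section over every completion. By the results just recalled, it has a point over every completion. Apply (2). $\square$

**Corollary 6.3.** *The following assertions are equivalent.*

*i) Some projective hyperbolic curve satisfies Conjecture 1.1 over all finite extensions of its field of constants.*

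*ii) Conjecture 1.1 holds, over every number field, for all hyperbolic curves of genus at most 2.*

*iii) Conjecture 1.1 holds, over every number field, for all hyperbolic curves whose completion has a Galois pencil.*

*If the word "projective" is deleted from i), the resulting assertion is equivalent to Conjecture 1.1 for all hyperbolic curves of genus at most 1 over all number fields. It implies Conjecture 1.2 over every finitely generated extension of $\mathbf Q$.*

**Proof of Corollary 6.3.** Theorem 1.5 and Lemma 6.2 show that i) implies iii). Every projective curve of genus at most 2 has a Galois pencil, so iii) implies ii). Clearly ii) implies i).

The second equivalence follows in the same way from Theorem 1.5 a). For the last assertion, combine Theorem 1.4 ii) with the theorem of Saïdi and Tyler [14, Theorem C]: Conjecture 1.2 over all number fields implies it over all finitely generated extensions of $\mathbf Q$. $\square$

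In particular, a single counterexample of genus 2 would make Conjecture 1.1 fail for *every* projective hyperbolic curve, over a suitable number field.

**Corollary 6.4.** *Assume assertion i) of Corollary 6.3. Then every projective curve $C$ over a number field $K$ has a dense open subset, and a projective double cover, that satisfy Conjecture 1.1 over all finite extensions of $K$.*

**Proof of Corollary 6.4.** Choose a nonconstant $\varphi\in K(C)$. Choose a separable sextic $P\in K[x]$ whose roots are not branch values of $\varphi$.

The open subset $\varphi^{-1}(T_K)$ maps to $T$. The double cover $y^2=P(\varphi)$ is ramified, hence geometrically connected, and it maps to the genus 2 curve $y^2=P(x)$. Apply Corollary 6.3, Proposition 5.1 and Lemma 6.2. $\square$

### 6.3. Finite descent.

A projective curve $C/K$ is *good*, in the sense of Stoll, if $C(\mathbf A_K)_\bullet^{\text{f-cov}}=C(K)$; we use the term for genus at least 2. The next statement does not depend on [11]. It replaces the curve $y^2=x^6+1$ in Stoll's observation by an arbitrary one.

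**Corollary 6.5.** *Suppose that one projective curve of genus at least 2 is good over all finite extensions of its field of constants. Then every projective curve of genus at least 2 with a Galois pencil is good, over every number field.*

**Proof of Corollary 6.5.** By Theorem 1.5, it suffices to show that a projective curve $C/K$ of genus at least 2 is good if and only if its Selmer sections are geometric.

If $C$ is good, the local points of a Selmer section come from one rational point. The section is then geometric, by Proposition 3.2.

Conversely, suppose that the Selmer sections are geometric, and let $(y_v)$ survive finite descent. By a theorem of D. Harari and J. Stix [7, Theorem 2.1], there is a section $s$ whose restriction to each $K_v$ is conjugate to the section of $y_v$. It is Selmer, so it comes from a point $y\in C(K)$.

Lemma 2.2 gives $y_v=y$ at all finite places. Theorem 3.1, with $D=\{y\}$, shows that $(y_v)=y$ in $C(\mathbf A_K)_\bullet$. $\square$

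**Remark 6.6.** If every projective hyperbolic curve $C$ satisfied $C\Rightarrow Q$, then Corollary 5.4 would reduce all of Conjecture 1.1 to any one projective curve. This is predicted by the conjecture of Bogomolov and Tschinkel on unramified correspondences, which remains open.

For an affine test curve, one should not expect the method to cover all affine curves of genus 2. A. Landesman and B. Poonen [9] show that every complex projective curve of genus at least 2 has a point whose complement has no finite étale cover with a nonconstant map to $\mathbf G_m$. They conjecture the same over $\overline{\mathbf Q}$.
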